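\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A (Uchida)}
\newtheorem*{thmB}{Theorem B (Sa\"\i di--Tamagawa)}
\newtheorem*{thmC}{Theorem C (The Varieties for which Uchida's Theorem Holds)}
\newtheorem*{thmD}{Theorem D (A Finite-Exponent Version of Uchida's Theorem)}
\newtheorem*{corE}{Corollary E}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathfrak M}
\newcommand{\ov}{\overline}
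\newcommand{\isom}{\xrightarrow{\sim}}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PGL}{PGL}

\title[A finite-exponent birational anabelian theorem]{A finite-exponent version of Grothendieck's birational anabelian conjecture for curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the varieties $\CC$ of finite groups for which a global field of characteristic $p$ can be recovered from its geometrically pro-$\CC$ Galois group together with the geometric subgroup. This is possible exactly when some group in $\CC$ has a commutator subgroup which is not a $p$-group. For varieties of groups of order prime to $p$, the profinite group alone determines the field if and only if the variety is nonabelian. In particular, the geometric part may be taken of exponent $\ell$ and class two, for any odd prime $\ell\ne p$.
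\end{abstract}

\maketitle

\noindent \S0. Introduction\\
Part I.\\
\S1. Generalities on Varieties of Groups and on Characters\\
\S2. Isomorphisms between Geometrically Pro-$\CC$ Galois Groups\\
Part II.\\
\S3. Constructible Relations on Curves\\
\S4. The Main Theorem\\
\S5. Sharpness of the Main Theorem

\setcounter{section}{-1}
\section{Introduction}

Consider two proper, smooth, geometrically connected curves $X$ and $Y$ over finite fields $k$ and $k'$, with function fields $K$ and $L$, and let $p$ be the characteristic of $k$. Put $\ov K=K\bar k$, $\ov G_K=\Gal(K^{\rm sep}/\ov K)$ and $\Gamma=\Gal(\bar k/k)$. The absolute Galois group of $K$ is an extension
\[1\to\ov G_K\to G_K\to\Gamma\to1 .\]
Define $\ov L$, $\ov G_L$ and $\Gamma'$ in the same way. The subject begins with the following theorem [Uchida].

\begin{thmA}
Every isomorphism $G_K\isom G_L$ is induced by a unique isomorphism $K^{\rm sep}\isom L^{\rm sep}$ which carries $K$ onto $L$.
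\end{thmA}

One would like to know how much of $G_K$ is needed here. A \emph{variety of finite groups} is a nonempty class $\CC$ of finite groups closed under subgroups, quotients and finite products. Let $\ov G_K^{\CC}$ be the maximal pro-$\CC$ quotient of $\ov G_K$. By [Harbater] and [Pop], it is the free pro-$\CC$ group of countable rank, whatever $K$ may be. The \emph{geometrically pro-$\CC$ Galois group} of $K$ is
\[G_K^{(\CC)}=G_K/\ker(\ov G_K\to\ov G_K^{\CC}),\qquad 1\to\ov G_K^{\CC}\to G_K^{(\CC)}\to\Gamma\to1 .\]
We write $G_K^{(\Sigma)}$ when $\CC$ consists of all $\Sigma$-groups for a set $\Sigma$ of primes. Sa\"\i di and Tamagawa asked for which $\Sigma$ Theorem A survives. They treated the set of all primes other than $p$ in [Sa\"\i di-Tamagawa1], and then proved the following [Sa\"\i di-Tamagawa2, Theorem C].

\begin{thmB}
Suppose that the part of the cyclotomic character of $k$ at the primes outside $\Sigma$ is not injective. Suppose also that $\Sigma$ satisfies their condition $(\epsilon_X)$, which bounds the prime-to-$\Sigma$ torsion of the jacobian of $X$. Then every isomorphism $G_K^{(\Sigma)}\isom G_L^{(\Sigma)}$ is induced by a unique isomorphism of the corresponding field extensions.
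\end{thmB}

The first hypothesis forces $\Sigma$ to be infinite. The proof recovers $K^\times$ up to finitely many constants, so it needs roots of functions of all orders divisible only by primes in $\Sigma\setminus\{p\}$. We consider the problem for all varieties, including those of finite exponent.

\begin{question}
For which varieties $\CC$ does $G_K^{(\CC)}$ determine $K$?
\end{question}

Call an isomorphism $G_K^{(\CC)}\isom G_L^{(\CC)}$ \emph{admissible} if it carries $\ov G_K^{\CC}$ onto $\ov G_L^{\CC}$. It is not required to preserve the Frobenius elements. The \emph{test groups} for the characteristic $p$ are the following, where $\ell$ and $r$ are primes:
\begin{itemize}
\item $\Heis_\ell$, the group of unipotent upper triangular $3\times3$ matrices over $\F_\ell$, for $\ell\ne p$;
\item $\Aff_{r,\ell}=\F_r(\mu_\ell)\rtimes\mu_\ell$, for $r\neq p$ and $\ell\ne r$. Here $\ell=p$ is allowed.
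\end{itemize}
For example, $\Heis_2$ is dihedral of order $8$ and $\Aff_{3,2}=S_3$. Our answer is as follows.

\begin{thmC}
For a prime $p$ and a variety $\CC$ of finite groups, the following are equivalent.
\begin{enumerate}
\item[(i)] Global fields $K$, $L$ of characteristic $p$ are isomorphic whenever there is an admissible isomorphism $G_K^{(\CC)}\isom G_L^{(\CC)}$.
\item[(ii)] Some group in $\CC$ has a commutator subgroup which is not a $p$-group.
\item[(iii)] $\CC$ contains a test group.
\end{enumerate}
Moreover, every isomorphism is admissible if $\CC$ omits some finite $p$-group, or if $\CC$ contains a nonabelian $\ell$-group for some prime $\ell\ne p$.
\end{thmC}

The positive half has a functorial form, in which $L$ may have any positive characteristic.

\begin{thmD}
Suppose that $\CC$ contains a test group $T=\Heis_\ell$ or $T=\Aff_{r,\ell}$, and let $\sigma:G_K^{(\CC)}\isom G_L^{(\CC)}$ be an admissible isomorphism.
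\begin{enumerate}
\item[(i)] There is a unique field isomorphism $\psi:\ov K\isom\ov L$ which induces the same map $\ov G_K^{\rm ab}/\ell\to\ov G_L^{\rm ab}/\ell$ as $\sigma$. It is Galois-equivariant with respect to $\sigma$, and $\psi(K)=L$.
\item[(ii)] Let $\mathcal T$ be the variety generated by $T$. Let $\DD$ be a variety such that $\CC$ contains every finite group having a normal subgroup in $\mathcal T$ with quotient in $\DD$. Then the isomorphism $G_K^{(\DD)}\isom G_L^{(\DD)}$ induced by $\sigma$ arises from a commutative diagram of fields
\[\begin{CD}\widetilde K@>\sim>>\widetilde L\\@AAA@AAA\\K@>\sim>>L\end{CD}\]
whose vertical arrows are the extensions with these Galois groups. If $\DD=\CC$, the diagram is unique.
\end{enumerate}
\end{thmD}

\begin{corE}
{\rm(i)} Let $\CC$ be a variety of finite groups of order prime to $p$. Global fields $K$ of characteristic $p$ are determined by the profinite groups $G_K^{(\CC)}$ if and only if $\CC$ contains a nonabelian group.

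{\rm(ii)} The conclusion of Theorem B holds for every $\Sigma\not\subset\{p\}$. It fails for $\Sigma\subset\{p\}$.
\end{corE}

\begin{note}
One point is left open. Some varieties which satisfy (ii) in Theorem C contain all $p$-groups, but only abelian $\ell$-groups for $\ell\neq p$. For these we do not know in general whether every isomorphism is admissible; see Proposition \ref{adm}.
\end{note}

\noindent\emph{Strategy of Proof.} We work with characters of the single prime order $\ell$, over all constant field extensions at once.

\step1 We construct a bijection $\phi:X(\bar k)\to Y(\bar k')$ which preserves the ramification and the Frobenius values of these characters. For $\Heis_\ell$ this comes from cup products. For $\Aff_{r,\ell}$ we first recover the cohomology of the characters modulo $r$, with the action of an unknown power of Frobenius. We then read off the Frobenius values from vanishing cycles in a family of characters.

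\step2 We show that $\phi$ preserves certain constructible relations between points. For $\ell\ne p$, they record where the $p$-rank of an abelian cover of exponent $\ell$ drops as its branch points move. For $\ell=p$, they are additive relations between values of functions.

\step3 We prove that these relations are not locally modular. A theorem of Hasson and Sustretov then produces one rational function on $X$ which $\phi$ carries to a rational function on $Y$.

\step4 By inducing characters to the common rational subfield, we show that $\phi$ itself is algebraic.

\smallskip
Several of these ideas have earlier sources. Places are recovered from Hilbert symbols in [PSCL]; the symbols of $K$ alone do not determine $K$ ([PSCL], [Czoga\l a]). Model theory was applied to the reconstruction of curves in [Zilber], and through that work to $L$-functions in [Booher-Voloch]. The use of Hasse--Witt invariants of cyclic covers in anabelian geometry appears in [Tamagawa]. Step 4 adapts the argument with monomial representations in [CdSLMS], where function fields are recovered from the $L$-functions of all their abelian characters. For the projective line and $\ell=2$, Theorem \ref{global} below is close to the theorem of [Carlitz].

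There are related results for other fields. For number fields, see [Sa\"\i di-Tamagawa3] on finite-step solvable quotients and [Karshon-Shusterman] on pro-$\ell$-by-cyclotomic quotients. For mod $\ell$ reconstruction in higher dimension over algebraically closed fields, see [Topaz] and [OpenAI].

Part I is the local theory: \S1 contains preliminaries, and \S2 carries out Step 1. Part II is the global theory: \S3 studies the constructible relations, \S4 proves Theorem D, and \S5 gives the counterexamples which complete the proof of Theorem C.

\section*{Part I}

\section{Generalities on Varieties of Groups and on Characters}

\begin{lemma}[Test Groups]\label{test}
Conditions {\rm(ii)} and {\rm(iii)} of Theorem C are equivalent. A variety which contains a nonabelian $\ell$-group contains $\Heis_\ell$.
\end{lemma}

\begin{proof}
A nonabelian $\ell$-group has a subquotient $P=\langle x,y\rangle$ in which $[x,y]$ is central of order $\ell$. Let $w\in P$ have maximal order, and put $\tilde x=(x,w,1)$ and $\tilde y=(y,1,w)$ in $P^3$. The subgroup $\langle\tilde x^\ell,\tilde y^\ell\rangle$ is central in $\langle\tilde x,\tilde y\rangle$ and meets $P\times1\times1$ trivially. The quotient is therefore $\Heis_\ell$. This proves the second assertion.

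Clearly (iii) implies (ii). Conversely, let $G\in\CC$ be as in (ii). Suppose that $G$ has no normal $r$-complement for some prime $r\ne p$. By Frobenius' normal complement theorem, some element $y$ of $\ell$-power order, with $\ell\ne r$, normalizes an $r$-subgroup $R$ without centralizing it. Then $y$ acts nontrivially on the Frattini quotient of $R$. After replacing $y$ by a power, it acts there with order $\ell$, and $\Aff_{r,\ell}$ is a quotient of $R\langle y\rangle$.

Otherwise, the intersection of the normal $r$-complements for $r\ne p$ is a normal $p$-subgroup, and the quotient embeds in the product of the other Sylow subgroups. One of these must be nonabelian, and the second assertion applies.
\end{proof}

Let $q=\#k$, and let $g$ be the genus of $X$. Write $k_n$ for the extension of $k$ of degree $n$, and put $K_n=Kk_n$ and $\Gamma_n=\Gal(\bar k/k_n)$. Let $\Fr\in\Gamma$ and $\Fr'\in\Gamma'$ be the geometric Frobenius elements. ``Almost all'' means all but finitely many.

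Fix a prime $\ell$. For a field $F$, put $\Xi(F)=\Hom(G_F,\mu_\ell(\mathbb C))$; its elements will simply be called \emph{characters}. The map $\Xi(K_n)\to\Xi(\ov K)^{\Gamma_n}$ is onto, its kernel consists of the \emph{constant} characters, and $\Xi(\ov K)=\varinjlim\Xi(K_n)$.

For a character $\chi$, let $\supp\chi\subset X(\bar k)$ be its ramification locus and $c(\chi)$ the degree of its Artin conductor. If $\chi\in\Xi(K_n)$ and $x\in X(k_n)\setminus\supp\chi$, then $\chi(x)$ denotes the value of $\chi$ on the geometric Frobenius at $x$ relative to $k_n$. For a finite set $S\subset X(\bar k)$, let $N_S\subset\Xi(\ov K)$ be the group of characters unramified on $S$.

Suppose that $\ell=p$ or $\ell\mid q-1$. By Artin--Schreier or Kummer theory and weak approximation, a character of $K$ can be prescribed at finitely many places. We refer to this, and to its limit over the fields $K_n$, as \emph{approximation}. It gives $N_SN_{S'}=N_{S\cap S'}$. Also, every set of two points is the support of a character of $\ov K$. This follows from Riemann--Roch if $\ell=p$, and from the divisibility of the jacobian otherwise.

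\begin{lemma}\label{AS}
Let $\ell=p$, $a\in X(k)$ and $j>2g$. The characters of $K_n$ of conductor at most $(pj+1)a$ are the Artin--Schreier characters of the functions in $H^0(X_{k_n},\OO(pj\,a))$.
\end{lemma}

\begin{proof}
One inclusion is clear. Put $\wp(y)=y^p-y$, and let $f\in K_n$ define a character with such a conductor. At each place $v$ there is a local function $y_v$, almost always zero, with $f-\wp(y_v)\in\OO(pj\,a)_v$. As $H^1(\OO(ja))=0$, there is $y\in K_n$ with $y-y_v\in\OO(ja)_v$ for all $v$. Then $f-\wp(y)\in H^0(\OO(pj\,a))$.
\end{proof}

\begin{lemma}[Rigidity]\label{rigid}
{\rm(i)} Let $S$ be finite. A permutation $\pi$ of $X(\bar k)$ which preserves $\supp\chi$ for every $\chi$ in a subgroup of finite index of $N_S$ fixes almost all points.

{\rm(ii)} An automorphism of the field $\ov K$ which fixes almost all places is the identity.

{\rm(iii)} Two isomorphisms $\ov K\isom\ov L$ which induce the same map on a subgroup of finite index of $\Xi(\ov K)$ are equal.
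\end{lemma}

\begin{proof}
(i) Otherwise, for any $m$, there are $m$ disjoint two-point sets $\{x_i,\pi x_i\}$ outside $S$. Choose $\chi_i\in N_S$ ramified at $x_i$ and at no other of these $2m$ points. No nontrivial product of powers of the $\chi_i$ has $\pi$-stable support. So the index is at least $\ell^m$ for every $m$, which is absurd.

(ii) Let $f$ be nonconstant, and suppose that $f$ and $1+f$ are units at the places which are moved. The automorphism preserves their divisors, so it sends them to $cf$ and $c'(1+f)=1+cf$ with $c,c'$ constant. Hence $c=1$. Such functions $f$ generate $\ov K$.

(iii) Combine (i) and (ii).
\end{proof}

We shall also use B.~H.~Neumann's lemma: if finitely many cosets of subgroups cover a group, then one of these subgroups has finite index.

\begin{definition}\label{equiv}
Fix an isomorphism $\Gamma\isom\Gamma'$, $\Fr\mapsto(\Fr')^u$, with $u\in\hat\Z^\times$. An \emph{$\ell$-equivalence} from $X$ to $Y$ consists of an equivariant bijection $\phi:X(\bar k)\to Y(\bar k')$ and of group isomorphisms $\Xi(K_n)\isom\Xi(L_n)$, $\chi\mapsto\chi'$, compatible with restriction, such that:
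\begin{enumerate}
\item[(a)] $\supp\chi'=\phi(\supp\chi)$;
\item[(b)] for all multiples $n$ of some integer $n_0$, we have $\chi'(\phi x)=\chi(x)$ for $\chi\in\Xi(K_n)$ and $x\in X(k_n)\setminus\supp\chi$.
\end{enumerate}
\end{definition}

The mere existence of an equivariant bijection $\phi$ gives $\#X(k_n)=\#Y(k'_n)$ for all $n$. By the Weil bound, $\#k'=q$. The zeta functions, and hence the genera, then agree.

\section{Isomorphisms between Geometrically Pro-$\CC$ Galois Groups}

Let $\sigma:G_K^{(\CC)}\isom G_L^{(\CC)}$ be admissible, and suppose that $\CC$ contains a test group $\Heis_\ell$ or $\Aff_{r,\ell}$. Then $\sigma$ sends $\Fr$ to $(\Fr')^u$ for some $u\in\hat\Z^\times$, and it restricts to isomorphisms $G_{K_n}^{(\CC)}\isom G_{L_n}^{(\CC)}$. For a character $\chi$, put
\[\theta\chi=\chi\circ\sigma^{-1},\qquad\chi'=(\theta\chi)^u .\]

\begin{proposition}[Local Correspondence]\label{local}
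There is a bijection $\phi$ which, together with the maps $\chi\mapsto\chi'$, forms an $\ell$-equivalence.
\end{proposition}

\subsection*{The case of $\Heis_\ell$}
For a place $v$ of $K$, let $R_v\subset\Xi(K)$ be the group of characters trivial on the decomposition group at $v$.

\begin{lemma}[Places from Cup Products]\label{cup}
Suppose that $\ell\mid q-1$. Consider the $\F_\ell$-bilinear forms on $\Xi(K)$ which factor through the cup product into $H^2(K,\Z/\ell)$. The left kernels of those of rank $2$ are precisely the groups $R_v$.
\end{lemma}

\begin{proof}
Identify $\Xi(K)$ with $K^\times/K^{\times\ell}$. By the local-global principle for the Brauer group, the forms in question are the sums $\sum_vc_v(\ ,\ )_v$ of Hilbert symbols, with arbitrary $c_v\in\F_\ell$. For $e\in\F_\ell$, put $S_e=\{v:c_v\ne e\}$. If $S_e$ is finite, then by the product formula and approximation the form has rank $2\#S_e$ and kernel $\bigcap_{v\in S_e}R_v$. So it suffices to show that some $S_e$ is finite when the rank is finite.

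Let $f$ be in the left kernel. The id\`ele $(f^{c_v})_v$ pairs trivially with $K^\times$. By class field theory it is congruent to some $f_1\in K^\times$ modulo $\ell$-th powers. Every place which splits in $K(f^{1/\ell})$ then splits in $K(f_1^{1/\ell})$. By Chebotarev's theorem, $f_1\equiv f^e$ for some $e$, and so $f\in\bigcap_{v\in S_e}R_v$. Thus the kernel is covered by these $\ell$ intersections. By Neumann's lemma one of them has finite index, and the corresponding $S_e$ is finite by approximation.
\end{proof}

This description of places is compatible with any finite separable extension whose ramification indices are prime to $\ell$. Indeed, if $w$ lies above $v$, the inverse image of $R_w$ in $\Xi(K)$ is a proper subgroup containing $R_v$. By approximation, it contains no other $R_{v_1}$.

\begin{proof}[Proof of Proposition \ref{local} for $\Heis_\ell$]
A sum $\sum_{i=1}^m\chi_i\cup\eta_i$ vanishes in $H^2(K_n,\Z/\ell)$ if and only if the homomorphism $(\chi_i,\eta_i)_i:G_{K_n}\to(\Z/\ell)^{2m}$ lifts to the central product of $m$ copies of $\Heis_\ell$. That group lies in $\CC$, so any lift factors through $G_{K_n}^{(\CC)}$. Hence $\theta$ preserves the kernel of the cup product. In particular $L$ does not have characteristic $\ell$, since otherwise its cup products would all vanish.

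Take $n$ such that $K_n$ and $L_n$ both contain the $\ell$-th roots of unity. Lemma \ref{cup} gives a bijection $v\mapsto w$ between their places with $\theta R_v=R_w$. These bijections are equivariant and compatible as $n$ grows. Let $\phi$ be their limit. A character is unramified at $x$ exactly when it becomes locally trivial at $x$ over some constant extension. This gives (a).

For (b), choose a constant character $\kappa$ such that $\chi\kappa^{-1}$ is locally trivial at $x$. Then
\[\chi'(\phi x)=\kappa'\bigl((\Fr')^n\bigr)=\theta\kappa\bigl((\Fr')^{nu}\bigr)=\kappa(\Fr^n)=\chi(x).\qedhere\]
\end{proof}

\subsection*{The case of $\Aff_{r,\ell}$}
Fix an isomorphism $\mathbb C\simeq\ov\Q_r$, and let $\mathfrak r$ be the maximal ideal of the ring of integers of $\ov\Q_r$. By reduction, a character takes values in $E=\F_r(\mu_\ell)$.

For $\chi\in\Xi(K_n)$, let $H(\chi)$ and $\ov H(\chi)$ be the groups $H^1(X_{\bar k},j_*\chi)$ with coefficients in $\ov\Q_r$ and in $E$ respectively, where $j$ is the inclusion of the generic point. They are eigenspaces in the cohomology of a cover of degree prime to $r$, so the second is the reduction of the first. Their dimension is $2g$ if $\chi$ is constant, and $2g-2+c(\chi)$ otherwise.

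\begin{lemma}[Recovering the Cohomology modulo $r$]\label{ulm}
Put $M=H^1(\ov K,E(\chi))$. Then $\ov H(\chi)=\bigcap_{m\ge1}(\Fr^{nm}-1)M$.
\end{lemma}

\begin{proof}
The group $\ov H(\chi)$ is the kernel of the restriction $M\to\bigoplus_xH^1(I_x,E(\chi))$ to the inertia groups. As $r\ne p$, the target is a direct sum of finite $\Gamma_n$-modules, so the analogous intersection in it is zero. This gives the inclusion $\supset$.

The Hochschild--Serre sequence identifies $M/(\Fr^{nm}-1)M$ with $H^2(K_{nm},E(\chi))$, compatibly with localization. So the image of $\ov H(\chi)$ in this quotient is everywhere locally trivial. By Poitou--Tate duality [NSW, \S8.6], the group of locally trivial classes is dual to the group of locally trivial classes in $H^1(K_{nm},E(\chi^{-1})(1))$. The latter group vanishes by Chebotarev's theorem, because the module becomes trivial over an extension of degree prime to $r$. This gives the other inclusion.
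\end{proof}

Let $Z$ be a smooth proper curve over $k$, possibly disconnected. By a \emph{class function on $Z$} we mean a locally constant complex class function $h$ on the absolute Galois group of the function field of each component. For $z\in Z(k_n)$, the elements of a decomposition group at $z$ which induce $\Fr^n$ form a coset of inertia. Let $h_n(z)$ be the mean of $h$ on this coset.

\begin{lemma}[Boundary Terms]\label{boundary}
Let $h$, $h'$ be class functions on two such curves $Z$, $Z'$, and let $D\subset Z$, $D'\subset Z'$ be finite closed subsets. Suppose that, for some $m$ and all $n\equiv1\pmod m$,
\[\sum_{z\in(Z\setminus D)(k_n)}h_n(z)=\sum_{z\in(Z'\setminus D')(k_n)}h'_n(z).\]
Then $\sum_{z\in D(k)}h_1(z)=\sum_{z\in D'(k)}h'_1(z)$.
\end{lemma}

\begin{proof}
Write $h$ as a linear combination of characters of Artin representations. For each of these, the mean over the coset is the trace of Frobenius on the inertia invariants. The trace formula and Weil's theorem give
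\[\sum_{z\in Z(k_n)}h_n(z)=e_n(1+q^n)+\sum_id_i\alpha_i^n,\qquad|\alpha_i|=q^{1/2},\]
where $e_n$ is periodic in $n$. There is a similar formula for $h'$. Replace $m$ by a multiple, so that $e_n$, $e'_n$ and the sums over $D(k_n)$ and $D'(k_n)$ are constant for $n\equiv1\pmod m$. The difference of the last two sums is then a constant which equals $(e_1-e'_1)(1+q^n)$ plus a combination of exponentials of modulus $q^{n/2}$. By linear independence of exponentials, $e_1=e'_1$ and the constant is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local} for $\Aff_{r,\ell}$]
\leavevmode

\step1 \emph{The bijection.}
A cocycle $\ov G_K\to E(\chi)$ defines, together with $\chi$, a homomorphism to $\Aff_{r,\ell}$. So the module $M$ in Lemma \ref{ulm} can be computed from $\ov G_K^{\CC}$. The subgroup $(\Fr^{nm}-1)M$ does not depend on the choice of a generator of $\Gamma_{nm}$. Hence $\sigma$ preserves the intersection in that lemma.

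If $L$ had characteristic $r$, then $H^2(L_m,E)$ would vanish for all $m$. The intersection for the trivial character would be the infinite group $H^1(\ov L,E)$, whereas it is finite for $K$. So the lemma applies to $L$ too, and $\sigma$ induces isomorphisms
\begin{equation}\label{Hiso}
\ov H(\chi)\isom\ov H(\theta\chi)\quad\text{carrying $\Fr^n$ to $(\Fr')^{nu}$}\qquad(\chi\in\Xi(K_n)).
\end{equation}

Comparing dimensions gives $c(\theta\chi)=c(\chi)$. Two characters have disjoint supports if and only if $c(\chi_1\chi_2)=c(\chi_1)+c(\chi_2)$. Thus $\theta N_{\supp\chi}=N_{\supp\theta\chi}$. The groups $N_{\{x\}}$ are the maximal proper subgroups among the products $N_{\supp\chi_1}N_{\supp\chi_2}$. We obtain an equivariant bijection $\phi$ with $\theta N_{\{x\}}=N_{\{\phi x\}}$. This proves (a), and shows that $\#k'=q$.

\step2 \emph{Notation.}
For $a\in X(k_n)$, let $V_a$ be the set of $x\in X(k_n)\setminus\{a\}$ such that $\varepsilon(x)=\varepsilon(a)$ for every everywhere unramified $\varepsilon\in\Xi(K_n)$. These are the points other than $a$ which split in a geometrically connected \'etale cover of degree at most $\ell^{2g}$. By the Weil bound, we can choose $n_0$ so that all its multiples $n$ satisfy
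\[\#V_a\ge3\ \text{for all $a$},\qquad q^n\equiv1\ (\mathrm{mod}\ r),\qquad q^n\equiv1\ (\mathrm{mod}\ \ell)\ \text{if $\ell\ne p$}.\]
Fix such an $n$, rename $k_n$ and $k'_n$ as $k$ and $k'$, and fix $a\in X(k)$. For $\chi\in\Xi(K)$ unramified at $a$, put
\[w(\chi)=\chi(a),\qquad w'(\chi)=\chi'(\phi a).\]
We must prove that $w=w'$.

For an operator whose eigenvalues are $r$-adic units, let $\br$ denote its Brauer trace: each eigenvalue is replaced by the root of unity of order prime to $r$ congruent to it, and these are added. Put $B_n(\chi)=\br(\Fr^n\mid H(\chi))$. By \eqref{Hiso}, this equals $\br((\Fr')^{nu}\mid H(\theta\chi))$.

Let $\Xi^+\subset\Xi(K)$ be the set of characters which are unramified at $a$ and ramified somewhere. On $\Xi^+$, define
\[b(\chi)=w(\chi)+\operatorname*{mean}_\varepsilon B_1(\chi\varepsilon)\ov{w(\varepsilon)},\qquad
b'(\chi)=w'(\chi)+\operatorname*{mean}_\varepsilon B_1(\chi\varepsilon)\ov{w'(\varepsilon)},\]
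where $\varepsilon$ runs over the everywhere unramified characters of $K$. Our tool is the identity
\begin{equation}\label{key}
b(\chi_0)\ov{w(\chi_1)}+w(\chi_0)\ov{b(\chi_1)}=b'(\chi_0)\ov{w'(\chi_1)}+w'(\chi_0)\ov{b'(\chi_1)}\qquad(\chi_0,\chi_1\in\Xi^+),
\end{equation}
which will be proved in stages.

\step3 \emph{A family of characters.}
We construct a smooth curve $Z^\circ$ over $k$ whose geometric points $z$ parametrize characters $\eta_z\in\Xi(\ov K)$, injectively and equivariantly. All unramified characters will occur. Every other $\eta_z$ will be ramified at $a$ and satisfy $c(\eta_z)=2$.

Suppose that $\ell\ne p$, and fix $e$ prime to $\ell$. Take the Kummer classes whose divisor is congruent modulo $\ell$ to $e(a-x)$ for some point $x$. They are parametrized by the pairs $(x,M)$, where $M$ is a line bundle with $M^\ell\simeq\OO(e(a-x))$. These pairs form a finite \'etale cover $Z^\circ$ of $X$. Zariski locally on $Z^\circ$, the Poincar\'e bundle gives a Kummer sheaf $\mathcal L$ on $X\times Z^\circ$ with fibres $\eta_z$. It is lisse away from $\{a\}\times Z^\circ$ and the graph of $x$. Two choices differ by a sheaf of rank one from $Z^\circ$.

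Suppose that $\ell=p$. Take the characters of conductor at most $2a$. With $j$ as in Lemma \ref{AS}, let $W\subset H^0(X,\OO(pj\,a))$ be spanned by one function for each pole order which occurs there and is not $p$ times the pole order of a function regular off $a$. Reduction of leading terms shows that $W\otimes\bar k$ maps bijectively onto the characters of $\ov K$ of conductor at most $(pj+1)a$. Write the polar part of $f$ at $a$ as $\sum f_i\varpi^{-i}$, with $\varpi$ a uniformizer. The conductor is at most $2a$ exactly when
\[\textstyle\sum_\nu(f_{ip^\nu})^{1/p^\nu}=0\qquad\text{for all $i>1$ prime to $p$}.\]
Raised to a power of $p$, these equations are additive polynomials. Let $Z^\circ\subset W$ be the reduced subgroup which they define. A $p$-power of the same expression for $i=1$ is a homomorphism $\tau:Z^\circ\to\mathbb G_a$. Its kernel is the finite group of unramified characters, and it is onto because $H^2(X_{\bar k},\Z/p)=0$. Let $\mathcal L$ be the Artin--Schreier sheaf of the universal function on $(X\setminus\{a\})\times Z^\circ$.

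In both cases, let $Z$ be the smooth compactification of $Z^\circ$. Construct $Z'^\circ\subset Z'$ in the same way from $Y$ and $\phi a$. By Step 1, $\theta$ gives an equivariant bijection $Z^\circ(\bar k)\to Z'^\circ(\bar k')$, provided that for $\ell\ne p$ the integer $e'$ is suitably chosen.

\step4 \emph{Its degeneration.}
For $\chi\in\Xi^+$, let $\mathcal F_\chi=R^1{\rm pr}_!(\chi\otimes\mathcal L)$. Here ${\rm pr}$ is the projection to $Z^\circ$ from the complement of $(\supp\chi\cup\{a\})\times Z^\circ$ and, if $\ell\ne p$, of the graph of $x$. This morphism is smooth and affine of relative dimension one, and the other $R^i{\rm pr}_!$ vanish. So $\mathcal F_\chi$ has no nonzero sections with finite support, by the dual form of Artin's vanishing theorem. Thus every stalk embeds into the inertia invariants of the generic fibre $V_\chi$.

Let $z\in Z^\circ(k_n)$, and let $\eta\in\Xi(K_n)$ be the extension of $\eta_z$ given by $\mathcal L$. Put $d=\dim H(\chi)$. If $\eta$ is ramified and its support is disjoint from that of $\chi$, the stalk is $H(\chi\eta)$, which is pure of weight one and of dimension $d+2$. This applies to almost all $z$. So $\dim V_\chi=d+2$, and $\mathcal F_\chi$ is lisse at all such $z$.

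If $\eta$ is unramified, the stalk has dimension $d+1$. It has a line of weight zero on which Frobenius acts by $\chi\eta(a)$, with quotient $H(\chi\eta)$. By [Deligne, 1.8.4], the graded piece ${\rm Gr}_i$ of the monodromy filtration of $V_\chi$ at $z$ is pure of weight $1+i$. Also ${\rm Gr}_1\simeq{\rm Gr}_{-1}(-1)$. The line occurs in ${\rm Gr}_{-1}$, so the one missing composition factor is its Tate twist. The semisimplification of $V_\chi$ at $z$ is therefore unramified. Since $q\equiv1\pmod r$, Frobenius has Brauer trace $B_n(\chi\eta)+2\chi\eta(a)$ on it.

Now fix $\chi_0,\chi_1\in\Xi^+$, and define class functions on $Z$ and $Z'$ by
\[h(\gamma)=\br(\gamma\mid V_{\chi_0})\ov{\br(\gamma\mid V_{\chi_1})},\qquad
h'(\gamma)=\br(\gamma^u\mid V_{\theta\chi_0})\ov{\br(\gamma^u\mid V_{\theta\chi_1})}.\]
They do not depend on the local choices of $\mathcal L$. Let $D\subset Z$ consist of the points of $Z\setminus Z^\circ$ and of the points where $\eta_z$ is unramified or has a ramification point in common with $\chi_0$ or $\chi_1$. Define $D'$ likewise. For $z\in(Z\setminus D)(k_n)$ we have
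\begin{equation}\label{match}
h_n(z)=B_n(\chi_0\eta)\ov{B_n(\chi_1\eta)}=h'_n(\theta z),
\end{equation}
because the middle term is unchanged when $\eta$ is multiplied by a constant character.

The mean of $h_1(z)$ over the $k$-points with $\eta_z$ unramified is
\[\operatorname*{mean}_\varepsilon\bigl(B_1(\chi_0\varepsilon)+2w(\chi_0\varepsilon)\bigr)\ov{\bigl(B_1(\chi_1\varepsilon)+2w(\chi_1\varepsilon)\bigr)}.\]
For $h'$ we get the same expression with $w'$ in place of $w$. On expanding, one sees that equality of these two means is exactly \eqref{key}. By Lemma \ref{boundary}, it remains to remove the contributions of the other points of $D$ and $D'$.

\step5 \emph{First cases of the identity.}
Let $\Lambda\subset\Xi(K)$ be the group of characters unramified on $X(k)$, and put $\Lambda^+=\Lambda\cap\Xi^+$. This is a cofinite subset of $\Lambda$. If $\ell\ne p$ and $\chi_0,\chi_1\in\Lambda^+$, the other points of $D$ and $D'$ are not rational. So \eqref{key} holds.

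If $\ell=p$, we prove \eqref{key} for all $\chi_0,\chi_1\in\Xi^+$. Through $\tau$ and $\tau'$, the map $\theta$ induces an additive equivariant bijection $\bar\theta:\bar k\to\bar k'$. It commutes with the trace maps of finite fields. For an additive character $\omega$ of $k_m$, let $\lambda_\omega$ be the pullback by $\tau$ of its Lang character. Its value at $z\in Z^\circ(k_{mn})$ is $\omega(\Tr_{k_{mn}/k_m}\tau z)$. Define $\lambda'_\omega$ in the same way from $\omega\circ\bar\theta^{-1}$. Then $h\lambda_\omega$ and $h'\lambda'_\omega$ have equal values at corresponding points outside $D$ and $D'$, over all extensions of $k_m$.

Write $h$ in terms of finitely many Artin representations. At a point of $Z\setminus Z^\circ$, the mean of $h\lambda_\omega$ is zero unless $\lambda_\omega^{-1}$ occurs in the restriction of one of them to inertia. Distinct $\omega$ give distinct characters of the inertia group of $\PP^1$ at infinity, and $\tau$ is finite. So the number of exceptional $\omega$ is bounded independently of $m$. The same holds for $Z'$.

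For $m$ large, choose $\omega$ which is not exceptional, and apply Lemma \ref{boundary} over $k_m$. Since $\tau=0$ at the unramified points, the sums of $h_m$ and of $h'_m$ over these points agree. If $m\equiv1$ modulo a sufficiently divisible integer, these are the sums for $m=1$. This proves \eqref{key}.

\step6 \emph{The equality $w=w'$ on $\Lambda$.}
We claim that $b$ is not a linear combination of $w$ and $w'$ on $\Lambda^+$. For $\chi\in\Lambda^+$, the trace formula gives $B_1(\chi\varepsilon)\equiv-\sum_{x\in X(k)}\chi\varepsilon(x)$ modulo $\mathfrak r$. Hence
\[b(\chi)\equiv-\sum_{x\in V_a}\chi(x)\pmod{\mathfrak r}.\]
If the claim failed, we would have $b(\chi\lambda)=b(\chi)$ whenever $\chi,\chi\lambda\in\Lambda^+$ and $\lambda\in\ker w\cap\ker w'$. By approximation, the values $\chi(x)$ can be chosen independently. It would follow that $\lambda(x)=1$ for all $x\in V_a$. But $\ker w\cap\ker w'$ has index at most $\ell^2$ in $\Lambda$, while $\#V_a\ge3$. This contradiction proves the claim.

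In particular, $b$ and $w$ are linearly independent on $\Lambda^+$. Varying $\chi_1$ in \eqref{key}, we see that they lie in the span of $b'$ and $w'$. The two spans are then equal, so $w'=\alpha b+\beta w$. The claim forces $\alpha=0$. Thus the homomorphism $w'/w$ is constant on a cofinite subset of the infinite group $\Lambda$, and so $w'=w$ on $\Lambda$. As $\Lambda$ contains the unramified characters, also $b'=b$ on $\Lambda^+$.

\step7 \emph{Conclusion.}
We first prove \eqref{key} in general for $\ell\ne p$. By approximation, some linear combination $\lambda=\sum d_i\lambda_i$ of elements of $\Lambda$ is the indicator function of $a$ on $X(k)$. Put $\lambda'=\sum d_i\lambda_i'$. If $n$ is prime to the degrees of the places ramified in the $\lambda_i$, these characters are unramified on $X(k_n)$. Step 6, applied over $k_n$ at each point $x\in X(k_n)$, then gives $\lambda'(\phi x)=\lambda(x)$.

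Pull $\lambda$ and $\lambda'$ back to $Z$ and $Z'$. By \eqref{match}, Lemma \ref{boundary} applies to $\lambda h$ and $\lambda'h'$. Only the points above $a$ and $\phi a$ contribute, and \eqref{key} follows.

Finally, let $\ell$ be arbitrary and $\chi_0\in\Xi^+$. By \eqref{key} and Step 6,
\[(b-b')(\chi_0)\,\ov w+(w-w')(\chi_0)\,\ov b=0\qquad\text{on }\Lambda^+.\]
Linear independence gives $w(\chi_0)=w'(\chi_0)$. This proves (b).
\end{proof}

We end this part by studying when an isomorphism can fail to be admissible.

\begin{proposition}[Invariance of the Geometric Subgroup]\label{adm}
Let $\CC$ be any variety, and suppose that some isomorphism $\sigma:G_K^{(\CC)}\isom G_L^{(\CC)}$ is not admissible. Then:
\begin{enumerate}
\item[(i)] $\CC$ contains every finite group which has a normal subgroup of $p$-power index in $\CC$. In particular, it contains all finite $p$-groups.
\item[(ii)] For $\ell\ne p$, every $\ell$-group in $\CC$ is abelian.
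\end{enumerate}
\end{proposition}

\begin{proof}
Identify the two groups by $\sigma$ and call the result $G$. Let $\Delta\ne\Delta'$ be the two geometric subgroups. By class field theory, a global function field has only one $\Z_s$-extension for each prime $s$ other than its characteristic. So the quotients $G/\Delta$ and $G/\Delta'$ differ only at $p$, and $L$ has characteristic $p$. Let $F$ be the fixed field of $\Delta\cap\Delta'$ over $K$. Then $\Gal(F/K)\simeq\hat\Z\times\Z_p$, and the image of $\Delta'$ in $\Gamma$ is $p^e\Z_p$ for some $e$.

(i) Let $T\in\CC$. By [Harbater], we can choose a multiple $n$ of $p^e$ such that $T$ is the group of a regular Galois extension of $k_n(t)$. Let $c_1,\dots,c_p$ be a basis of $k_{np}/k_n$. Pull this extension back along the $p$ conjugates of the linear form $\sum c_it_i$, which are algebraically independent. We obtain a Galois extension of $K_n(t_1,\dots,t_p)$ with group $T\wr\Z/p$ which is regular over $K_{np}$ (cf.\ [Fried-Jarden, \S13.8]).

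The extension $F/K_{np}$ has only finitely many subextensions of each degree. So Hilbert's irreducibility theorem gives a specialization, with the same group over $K_n$, which is linearly disjoint from $F$ over $K_{np}$. Its geometric Galois group is $T^p\in\CC$, so $T\wr\Z/p$ is a quotient of $G_{K_n}^{(\CC)}$. The group $\Delta\cap\Delta'$ maps onto $T^p$, and $\Delta'\cap G_{K_n}^{(\CC)}$ maps onto $\Z/p$. Since $\Delta'$ is pro-$\CC$, we get $T\wr\Z/p\in\CC$. Every group with $T$ as a normal subgroup of index $p$ embeds in this wreath product, and (i) follows by induction.

(ii) Otherwise $\Heis_\ell\in\CC$, by Lemma \ref{test}. Let $U\supset\Delta\cap\Delta'$ be an open subgroup whose fixed fields $K_U$ and $L_U$ contain the $\ell$-th roots of unity. The geometric Galois groups of $K_U/K$ and $L_U/L$ are $p$-groups. By (i), every homomorphism from $G_{K_U}$ or $G_{L_U}$ to a central product of copies of $\Heis_\ell$ factors through $U$. As before, Lemma \ref{cup} gives equivariant bijections between the places of $K_U$ and $L_U$, compatible as $U$ shrinks. Hence corresponding places of $K$ and $L$ have the same decomposition group in $G/(\Delta\cap\Delta')$.

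Let $\nu:G\to\Z_p$ be the $p$-part of $G/\Delta'$, and write $\nu(\Delta)=p^f\Z_p$. By Chebotarev's theorem, for every large $i$ there is a place of $K$ of degree $p^i$ at which $\nu\bmod p^{f+1}$ is unramified and nonzero on Frobenius. Its decomposition group has index at most $p^f$ in $G/\Delta'$. So $L$ has infinitely many places of degree at most $p^f$, which is absurd.
\end{proof}

\section*{Part II}

\section{Constructible Relations on Curves}

In this section all curves are over $\bar k$ or $\bar k'$. Let $\MM$ be a first-order structure on the set $X(\bar k)$ whose basic relations are constructible subsets of powers of $X$. Then $\MM$ is strongly minimal, and $X(\Omega)$ is an elementary extension of it for every algebraically closed field $\Omega\supset\bar k$. Algebraic closure in the sense of $\MM$ is a pregeometry, contained in field-theoretic algebraic closure.

The structure is \emph{locally modular} if, after naming one generic point, closed sets satisfy
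\[\dim(A\cup B)+\dim(A\cap B)=\dim A+\dim B\]
(see [Marker, Chapter 8]). This property persists when more points are named. We use three results.

\begin{enumerate}
\item[(M1)] If $\MM$ is not locally modular, it interprets an infinite field, possibly with parameters. This is the main theorem of [Hasson-Sustretov].
\item[(M2)] An infinite field interpretable in an algebraically closed field is definably isomorphic to that field [Poizat, Theorem 4.15].
\item[(M3)] If $\MM$ is locally modular, every definable subset of a group interpretable in $\MM$ is a finite Boolean combination of cosets of definable subgroups [Hrushovski-Pillay].
\end{enumerate}

\begin{proposition}[Recovering One Function]\label{onefn}
Suppose that $\MM$ is not locally modular. Let $\phi:X(\bar k)\to Y(\bar k')$ be a bijection which carries its basic relations to constructible sets. Then there are a field isomorphism $\alpha:\bar k\to\bar k'$ and separable nonconstant maps $t:X\to\PP^1$, $s:Y\to\PP^1$ such that $s(\phi x)=\alpha(t(x))$ for almost all $x$.
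\end{proposition}

\begin{proof}
Let $\mathfrak F$ be the field given by (M1), and name all points of $\MM$. In an elementary extension, take a nonalgebraic $f\in\mathfrak F$. It is definable from some points $x_1,\dots,x_m$. Let $i$ be minimal such that $f$ is algebraic over $x_1,\dots,x_i$. One of the elementary symmetric functions of the conjugates of $f$ over these points is not algebraic over $x_1,\dots,x_{i-1}$. So there is a definable partial map from the curve to $\mathfrak F$ with infinite image. By strong minimality it is defined almost everywhere and has fibres of bounded finite size. With the bounds fixed, this is a first-order condition on the parameters. Hence such a map exists in $\MM$ itself.

Transport $\mathfrak F$ and this map by $\phi$. By (M2), the two copies of $\mathfrak F$ are constructibly isomorphic to $\bar k$ and $\bar k'$. We obtain an isomorphism $\alpha$ and constructible functions $t$, $s$ with finite fibres such that $s\circ\phi=\alpha\circ t$. Off a finite set, each of $t$ and $s$ is a separable rational function raised to a power $p^\nu$ with $\nu\in\Z$. These powers can be absorbed into $\alpha$.
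\end{proof}

\begin{proposition}[Additive Relations]\label{additive}
Fix a point $a$ and a large integer $d$. Let $\mathcal R_N$ be the set of $(x_1,\dots,x_N,y_1,\dots,y_N)\in(X\setminus\{a\})^{2N}$ such that
\[\textstyle\sum_if(x_i)=\sum_if(y_i)\qquad\text{for all }f\in H^0(X,\OO(da)).\]
The structure with basic relations $\mathcal R_N$, $N\ge1$, is not locally modular.
\end{proposition}

\begin{proof}
Let $\iota:X\setminus\{a\}\to H^0(X,\OO(da))^\vee$ be the evaluation map. The differences $\iota(x)-\iota(y)$ generate a connected algebraic subgroup, each of whose elements is a sum of boundedly many differences. So this group is interpretable in the structure, and it contains a translate of the image of $\iota$ as a definable subset. Its definable subgroups are algebraic.

If the structure were locally modular, (M3) would show that the closure of the image of $\iota$ is a coset of an algebraic subgroup. As $d$ is large, there is a nonconstant $t$ with $t,t^{p+1}\in H^0(X,\OO(da))$. Projecting to these two coordinates, we would find that the graph of $z\mapsto z^{p+1}$ is a subgroup of $\mathbb G_a^2$. This is false.
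\end{proof}

For the rest of this section, $\ell\ne p$. Choose a power $Q>1$ of $p$ with $Q\equiv1\pmod\ell$, and put $m=(Q-1)/\ell$. For a finite set $S\subset X(\bar k)$, let $X_S\to X$ be the maximal abelian cover of exponent $\ell$ unramified outside $S$. Let $\gamma(S)$ be the $p$-rank of $X_S$.

The characters of this cover correspond to the pairs $(D,M)$, where $D$ is a divisor supported in $S$ with coefficients in $\{0,\dots,\ell-1\}$ and $M$ is a line bundle with $M^\ell\simeq\OO(D)$. The space $H^1(X_S,\OO)$ is the direct sum of the $H^1(X,M^{-1})$. The $Q$-th power Frobenius acts on each summand by
\[H^1(M^{-1})\to H^1(M^{-Q})\simeq H^1(M^{-1}(-mD))\to H^1(M^{-1}).\]
Let $\rho(D,M)$ be its stable rank, that is, the rank of its high powers. Then $\gamma(S)=\sum\rho(D,M)$.

The next lemma is the usual purity statement for $p$-ranks (cf.\ [Oort]).

\begin{lemma}\label{purity}
Consider a vector bundle with a $Q$-linear endomorphism on a smooth irreducible variety $B$. The stable rank is lower semicontinuous, and the locus where it is not maximal is empty or of pure codimension one.
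\end{lemma}

\begin{proof}
The fixed vectors form a scheme $P$ which is affine and \'etale over $B$. At a point of stable rank $\rho$, its geometric fibre has $Q^\rho$ points. This gives semicontinuity. By Zariski's main theorem, $P$ is open in the normalization $\ov P$ of $B$ in $P$. The inclusion is affine, so $\ov P\setminus P$ is empty or of pure codimension one. Its image in $B$ is the locus in question.
\end{proof}

Write $\Conf_N$ for the space of $N$ distinct ordered points. \'Etale locally on $\Conf_N(X)$, the pairs $(D,M)$ form families. So $\gamma$ is lower semicontinuous there, and it is below its maximum wherever one of its summands is below its generic value.

\begin{proposition}[Relations Given by $p$-Ranks]\label{prank}
Put $N=2\ell$. There is a finite set $S_0\subset X(\bar k)$ with the following property. Let $\mathcal R\subset\Conf_N(X\setminus S_0)$ be the locus where $\gamma(S_0\cup\{x_1,\dots,x_N\})$ is not maximal. Then the structure $\MM=(X(\bar k),\mathcal R)$ is not locally modular.
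\end{proposition}

\begin{proof}
We let the $N$ points collide, and compare $\mathcal R$ with a locus on the projective line.

\step1 \emph{The projective line.}
For distinct $a_1,\dots,a_N\in\mathbb A^1$, take $D=\sum a_i$ and $M=\OO(2)$ on $\PP^1$. The space $H^1(M^{-1})$ is a line. Frobenius acts on it by the coefficient $P(a)$ of $z^{Q-1}$ in $\prod_i(z-a_i)^m$. The polynomial $P$ is symmetric, and homogeneous of degree $Q-1$. Its value is $\pm1$ when $\ell$ of the $a_i$ are $0$ and the others are $1$. So $P$ is nonconstant and is divisible by no $a_i-a_j$. Hence it has a zero $a^0\in\Conf_N(\mathbb A^1)$.

The condition $\rho(\sum a_i,\OO(2))=0$ is invariant under the connected group $\PGL_2$. So every irreducible component of $\{P=0\}\subset\Conf_N(\mathbb A^1)$ has $\PGL_2$-invariant closure in $(\PP^1)^N$.

\step2 \emph{A degeneration of $X$.}
Among all pairs $(D,M)$ on $X$ with $D$ reduced and nonzero, choose $(D_0,M_0)$ to minimize the nonnegative integer
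\[\dim H^1(M^{-1})-\rho(D,M)=g-1+\deg M-\rho(D,M).\]
Let $S_0$ be the support of $D_0$, and put $\rho_0=\rho(D_0,M_0)$. Choose a point $o\notin S_0$ and a uniformizer $t$ at $o$.

Let $B$ be a small irreducible \'etale neighbourhood of $(0,a^0)$ in $\mathbb A^1\times\Conf_N(\mathbb A^1)$, with coordinates $(\epsilon,a)$. There are maps $x_i:B\to X\setminus S_0$ with $t(x_i)=\epsilon a_i$, and with $x_i=o$ where $\epsilon=0$. Blow up $X\times B$ along $\{o\}\times\{\epsilon=0\}$. This gives a family of curves with fibre $X$ for $\epsilon\ne0$. For $\epsilon=0$, the fibre is $X\cup\PP^1$, with $o$ glued to $\infty$, and the section $x_i$ passes through $a_i\in\PP^1$.

Multiplication by $\ell$ on the relative Picard space is \'etale. So, after shrinking $B$ in the \'etale topology, $\OO(D_0+\sum x_i)$ has an $\ell$-th root $\mathcal M$ which restricts to $M_0$ and $\OO(2)$ on the reducible fibres. The groups $H^1(\mathcal M^{-1})$ form a vector bundle on $B$, with a $Q$-linear endomorphism defined by the same formula as above.

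For $\epsilon\ne0$, the stable rank is at most $\rho_0+2$, by the choice of $(D_0,M_0)$. For $\epsilon=0$, there is a Frobenius-equivariant exact sequence
\[0\to\mathcal M^{-1}|_{\rm node}\to H^1(\mathcal M^{-1})\to H^1(X,M_0^{-1})\oplus H^1(\PP^1,\OO(-2))\to0 .\]
Frobenius is bijective on the first term, because the divisor avoids the node. So the stable rank is $\rho_0+2$ if $P(a)\ne0$, and $\rho_0+1$ if $P(a)=0$.

Thus the maximal stable rank on $B$ is $\rho_0+2$. By Lemma \ref{purity}, the rank is smaller on some prime divisor $W$ through the base point. This divisor is not contained in $\{\epsilon=0\}$, and $P$ vanishes on $W\cap\{\epsilon=0\}$. Choose a component $W_0$ of this intersection. It has dimension $N-1$, so it dominates a component $Z$ of $\{P=0\}$. The map $(x_1,\dots,x_N)$ sends $W\setminus\{\epsilon=0\}$ into $\mathcal R$.

\step3 \emph{A consequence of local modularity.}
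Suppose that $\MM$ is locally modular. Let $\kappa\ne\bar k$ be an algebraically closed extension of $\bar k$, so that the pregeometry is modular over $X(\kappa)$. Let $\Omega$ be an algebraic closure of $\kappa(W)$. Choose a valuation of $\Omega$ centred at the generic point of $(W_0)_\kappa$. The residue field of $\kappa(\epsilon)$ is $\kappa$, and the residues $\bar a=(\bar a_1,\dots,\bar a_N)$ form a generic point of $Z$ over $\kappa$.

As $\PGL_2$ is triply transitive, the equation of $Z$ involves at least four coordinates. Number them so that it involves the first three. Omitting any one of these three from $\bar a$ leaves elements which are algebraically independent over $\kappa$. In particular, each of the tuples $(a_1,a_2)$ and $(a_3,\dots,a_N)$ is algebraically independent over $\kappa(\epsilon)$. The same then holds for $(x_1,x_2)$ and $(x_3,\dots,x_N)$.

Over $X(\kappa)$, these two tuples have $\MM$-dimensions $2$ and $N-2$. Their union lies in $\mathcal R$, which is not dense, so it has dimension at most $N-1$. By modularity their closures share a point outside $X(\kappa)$. Hence some $c\in\Omega\setminus\kappa$ is algebraic both over $\kappa(x_1,x_2)$ and over $\kappa(x_3,\dots,x_N)$. It is transcendental over $\kappa(\epsilon)$, since $\epsilon,x_1,x_2$ are independent.

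Let $\kappa_0$, $\kappa_1$, $\kappa_2$ be the residue fields of the algebraic closures of
\[\kappa(\epsilon,c),\qquad\kappa(\epsilon,a_1,a_2),\qquad\kappa(\epsilon,a_3,\dots,a_N).\]
Then $\kappa_0\subset\kappa_1\cap\kappa_2$. Passing to residue fields cannot increase the transcendence degree of an extension. So $\kappa_1$ and $\kappa_2$ are the algebraic closures of $\kappa(\bar a_1,\bar a_2)$ and $\kappa(\bar a_3,\dots,\bar a_N)$. For the same reason, $\kappa_0/\kappa$ and $\kappa_1/\kappa_0$ have transcendence degree at most one, and hence exactly one.

Let $C\subset\PP^1\times\PP^1$ be the locus of $(\bar a_1,\bar a_2)$ over $\kappa_2$. It is an irreducible curve which is not horizontal, vertical or the diagonal. The locus over $\kappa_0$ is also a curve. Therefore $C$ is defined over $\kappa_0$, a field of transcendence degree one over $\kappa$.

\step4 \emph{The contradiction.}
Let $\delta\in\PGL_2$ be generic over $\kappa(\bar a)$. By Step 1, $\delta\bar a$ is again a generic point of $Z$ over $\kappa$. The curve attached to it in the same way is $\delta C$. All generic points of $Z$ are conjugate over $\kappa$, so $\delta C$ is also defined over a field of transcendence degree one over $\kappa$.

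Hence the $\PGL_2$-orbit of $C$ in the Chow variety has dimension at most one, and the stabilizer of $C$ contains a Borel subgroup. But the only irreducible curves in $\PP^1\times\PP^1$ stable under a Borel subgroup are the diagonal, one horizontal line and one vertical line. This is a contradiction.
\end{proof}

\section{The Main Theorem}

The global part of the argument is the following theorem, valid for any prime $\ell$.

\begin{theorem}\label{global}
Given an $\ell$-equivalence from $X$ to $Y$, there is a field isomorphism $\psi:\ov K\isom\ov L$ which induces $\phi$ on points and $\chi\mapsto\chi'$ on $\Xi(\ov K)$. Moreover $u=1$, the isomorphism $\psi$ is equivariant, and $\psi(K)=L$.
\end{theorem}

\begin{proof}
Throughout, $n$ is a sufficiently divisible multiple of $n_0$.

\step1 \emph{A common function.}
By Definition \ref{equiv}, the characters $\chi\in\Xi(K_n)$ and $\chi'$ have the same $L$-function. Comparing degrees gives $c(\chi')=c(\chi)$.

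Suppose that $\ell\ne p$. The zeta function of a model of $X_S$ over $k_n$ is the product of the $L$-functions in a finite group of characters. The image of this group defines a model of $Y_{\phi S}$. The $p$-rank is determined by the zeta function, so $\gamma(S)=\gamma(\phi S)$ for all $S$. Thus $\phi$ carries the relation of Proposition \ref{prank} to a constructible set.

Suppose that $\ell=p$. Fix a point $a$, and take $d=pj$ with $j$ large. Given a tuple $(x_i,y_i)_i$ of points other than $a$, choose $n$ so that $a$ and all these points are $k_n$-rational. By Lemma \ref{AS} and nondegeneracy of the trace, the tuple lies in $\mathcal R_N$ if and only if
\[\textstyle\prod_i\chi(x_i)=\prod_i\chi(y_i)\]
for all $\chi\in\Xi(K_n)$ with $\supp\chi\subset\{a\}$ and $c(\chi)\le d+1$. So $\phi$ carries the relations of Proposition \ref{additive} to the analogous relations on $Y$.

In either case, Proposition \ref{onefn} gives $\alpha$, $t$ and $s$. Identify $\bar k'$ with $\bar k$ by $\alpha$; this identifies $k'$ with $k$ and $\Fr'$ with $\Fr$. Identify $s$ with $t$. Now $\ov K$ and $\ov L$ are finite separable extensions of $\bar k(t)$. For almost all $z\in\PP^1(\bar k)$, both covers are \'etale above $z$ and $\phi$ maps the one fibre onto the other.

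\step2 \emph{Induced representations.}
Fix such a $z$, and let $S\subset X(\bar k)$ be its fibre. Choose $\chi_0\in\Xi(\ov K)$ ramified at exactly one point of $S$. Let $\chi\in\chi_0N_S$, and extend it to a character of $K_n$. Induce $\chi$ and $\chi'$ to the absolute Galois group of $k_n(t)$. At almost every place, the trace of Frobenius is the sum of the values of the character over the rational points of the fibre. These traces agree, so the two induced representations are isomorphic, by Chebotarev's theorem.

Restrict them to the absolute Galois group of $\bar k(t)$. The first is a direct sum of lines indexed by the $\bar k(t)$-embeddings of $\ov K$ into a separable closure. An inertia group at $z$ preserves each line, and acts nontrivially on exactly one. The stabilizer of this line is the absolute Galois group of the corresponding copy of $\ov K$, and it acts on the line by $\chi$. The same description holds for $\ov L$ and $\chi'$. An isomorphism of representations must match the two distinguished lines. So there is a $\bar k(t)$-isomorphism $\psi:\ov K\to\ov L$ with $\psi_*\chi=\chi'$ in $\Xi(\ov L)$.

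\step3 \emph{Independence of the character.}
There are only finitely many $\bar k(t)$-isomorphisms $\psi$. For each of them, the solutions of $\psi_*\chi=\chi'$ form a subgroup, and these subgroups cover $\chi_0N_S$. By Neumann's lemma, one $\psi$ satisfies the equation on a subgroup of finite index of $N_S$. By Lemma \ref{rigid}(i), this $\psi$ agrees with $\phi$ at almost all points.

Choose $n$ such that $\psi$ is defined over $k_n$. For every $\chi\in\Xi(K_n)$, the characters $\psi_*\chi$ and $\chi'$ agree on almost all Frobenius elements, so they are equal. Hence $\psi_*\chi=\chi'$ on all of $\Xi(\ov K)$. Comparing supports, we see that $\psi$ induces $\phi$ at every point.

Since $\psi$ is defined over $k_n$, the map $\phi$ commutes with $\Fr^n$. But $\phi\circ\Fr^n=\Fr^{nu}\circ\phi$, and $\Gamma$ acts faithfully on $Y(\bar k)$. So $u=1$. Now $\psi\circ\Fr$ and $\Fr\circ\psi$ induce the same map on points, and they are equal by Lemma \ref{rigid}(ii). Taking invariants gives $\psi(K)=L$.
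\end{proof}

\begin{proof}[Proof of Theorem D]
(i) Apply Proposition \ref{local} and Theorem \ref{global}. As $u=1$, we have $\psi_*=\theta$ on $\Xi(\ov K)$, which is the dual of $\ov G_K^{\rm ab}/\ell$. Uniqueness follows from Lemma \ref{rigid}(iii).

(ii) Let $U\subset G_K^{(\CC)}$ be the inverse image of an open normal subgroup of $G_K^{(\DD)}$. Let $K_U$ and $L_U$ be the fixed fields of $U$ and $\sigma(U)$. By the hypothesis on $\DD$, the group $G_{K_U}^{(\mathcal T)}$ is a quotient of $U$, and similarly for $L_U$. So $\sigma$ induces an admissible isomorphism $G_{K_U}^{(\mathcal T)}\isom G_{L_U}^{(\mathcal T)}$. Part (i) gives $\psi_U:\ov K_U\isom\ov L_U$.

For $\gamma\in G_K^{(\CC)}$, the maps $\psi_U\circ\gamma$ and $\sigma(\gamma)\circ\psi_U$ have the same effect on characters. They are equal by Lemma \ref{rigid}(iii). Thus $\psi_U$ is equivariant. For $U_1\subset U$, it follows that $\psi_{U_1}$ restricts to an isomorphism $\ov K_U\isom\ov L_U$. On characters, this restriction agrees with $\psi_U$ modulo the finite kernel of $\Xi(\ov L_U)\to\Xi(\ov L_{U_1})$. So they agree on a subgroup of finite index, and the same lemma shows that the restriction is $\psi_U$. The union of the $\psi_U$ is the required equivariant isomorphism $\widetilde K\isom\widetilde L$.

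If $\DD=\CC$, every character of $\ov K_U$ is trivial on the absolute Galois group of $\widetilde K$. So any equivariant isomorphism $\widetilde K\isom\widetilde L$ induces the same map as $\sigma$ on $\Xi(\ov K_U)$. It therefore restricts to $\psi_U$ for every $U$.
\end{proof}

\section{Sharpness of the Main Theorem}

Let $\CC_p$ be the variety of finite groups whose commutator subgroup is a $p$-group. Equivalently, these groups have a normal Sylow $p$-subgroup with abelian quotient.

\begin{proposition}\label{neg}
Suppose that $k'=k$ and that, for every prime $s\ne p$, the $s$-adic Tate modules of the jacobians of $X$ and $Y$ are isomorphic $\Gamma$-modules. Then $G_K^{(\CC_p)}\simeq G_L^{(\CC_p)}$, compatibly with the projections to $\Gamma$.
\end{proposition}

\begin{proof}
\leavevmode

\step1 \emph{The abelian part.}
Fix $s\ne p$. Let $D_X$ and $P_X$ be the groups of divisors and of principal divisors of $X_{\bar k}$, tensored with $\Z_s$. We show that $P_X\simeq P_Y$ as $\Z_s[\Gamma]$-modules.

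As $X$ has a rational divisor of degree one, $D_X/P_X\simeq\Z_s\oplus J_X[s^\infty]$. By hypothesis, this is isomorphic to $D_Y/P_Y$. The map $D_X\to D_X/P_X$ is onto on $\Gamma_n$-invariants for every $n$, since the Brauer group of $k_n$ is trivial. Hence any map from a discrete permutation module to $D_X/P_X$ lifts to $D_X$. The same holds for $Y$. Both projections from the fibre product of $D_X$ and $D_Y$ over their common quotient therefore split, as in Schanuel's lemma. We obtain
\[P_X\oplus D_Y\simeq P_Y\oplus D_X .\]

Let $\Pi$ be the direct sum of countably infinitely many copies of each $\Z_s[\Gamma/\Gamma_n]$. It absorbs $D_X$, $D_Y$ and itself under direct sums. So it suffices to show that $\Pi$ is a direct summand of $P_X$, and likewise of $P_Y$.

Given $n$, take a large $m$ prime to $s$. As $J_X(k_n)$ is finite, there are points $x,x'$ in distinct $\Gamma$-orbits of size $nm$ whose $\Gamma_n$-orbit sums are linearly equivalent. The difference of these sums defines a map $\Z_s[\Gamma/\Gamma_n]\to P_X$. It has a retraction, defined on $D_X$, which sends $\gamma x$ to $m^{-1}[\gamma]$ and all other points to zero. Choosing disjoint orbits for the different summands of $\Pi$ gives the assertion.

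By Kummer theory, the maximal abelian pro-$s$ quotient of $\ov G_K$ is $\Hom_{\Z_s}(P_X,\Z_s(1))$. So the maximal abelian prime-to-$p$ quotients of $\ov G_K$ and $\ov G_L$ are isomorphic $\Gamma$-modules. Call this module $A$. As $\Gamma$ is free, both $G_K^{(\CC_p)}$ and $G_L^{(\CC_p)}$ map onto $B=A\rtimes\Gamma$, with pro-$p$ kernels.

\step2 \emph{The pro-$p$ part.}
Let $B_2\to B_1\to B$ be surjections of profinite groups whose kernels are finite $p$-groups. We claim that every surjection $G_K^{(\CC_p)}\to B_1$ over $B$ lifts to a surjection onto $B_2$. By induction we may assume that $M=\ker(B_2\to B_1)$ is a minimal normal subgroup, and hence elementary abelian.

Since $H^2(G_K,M)=0$, lifts $G_K\to B_2$ exist. They factor through $G_K^{(\CC_p)}$, because the inverse image of $A$ in $B_2$ is pro-$\CC_p$. Their $M$-conjugacy classes form a torsor under $H^1(G_K,M)$.

This group is infinite. Indeed, by Artin--Schreier theory it equals $V/\wp V$, where $V=(M\otimes K^{\rm sep})^{G_K}$. Let $v$ be a place whose decomposition group acts trivially on $M$. Then $V$ is dense in $M\otimes K_v$, and $\wp K_v$ is open in $K_v$. So $V/\wp V$ maps onto the infinite group $M\otimes(K_v/\wp K_v)$.

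By minimality of $M$, a lift which is not onto factors through a section of $B_2\to B_1$. There are only finitely many classes of sections: $H^1(B_1,M)$ is finite, because a Sylow $p$-subgroup of $B_1$ is finitely generated. This proves the claim, and the same claim holds for $L$.

We finish by Iwasawa's back-and-forth argument. Start with the common quotient $B$. Given a common quotient $B_1$, enlarge it to any quotient $B_2$ of one of the two groups with $\ker(B_2\to B_1)$ finite. By the claim, $B_2$ is compatibly a quotient of the other group. Both groups are countably based, so by alternating sides we can exhaust both pro-$p$ kernels. Each group then maps isomorphically onto the inverse limit of the common quotients.
\end{proof}

\begin{lemma}\label{example}
For every $p$, there are curves as in Proposition \ref{neg} whose function fields are not isomorphic.
\end{lemma}

\begin{proof}
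Consider ordinary elliptic curves $\mathcal E$ over $\F_q$. For $s\ne p$, the module $T_s\mathcal E$ is free of rank one over $\operatorname{End}(\mathcal E)\otimes\Z_s$. So all these $\Gamma$-modules are determined by the trace $a$ of the Frobenius endomorphism $\pi$ and by the index of $\Z[\pi]$ in $\operatorname{End}(\mathcal E)$. This index divides $4q-a^2$. By the divisor bound, there are at most $q^{1/2+o(1)}$ possibilities.

On the other hand, there are at least $(q-p)/\log_pq$ ordinary $j$-invariants in $\F_q$ up to conjugation over $\F_p$. For large $q$, two curves with nonconjugate $j$-invariants have isomorphic Tate modules at all $s\neq p$. Their function fields are not isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem C and Corollary E]
Lemma \ref{test} gives the equivalence of (ii) and (iii), and Theorem D shows that (iii) implies (i). If (ii) fails, then $\CC\subset\CC_p$. The isomorphism of Proposition \ref{neg} then induces an admissible isomorphism $G_K^{(\CC)}\isom G_L^{(\CC)}$, so (i) fails by Lemma \ref{example}. The last assertion of Theorem C is contained in Proposition \ref{adm}.

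A variety of groups of order prime to $p$ omits $\Z/p$, so Corollary E(i) follows from Theorem C. If $\Sigma\not\subset\{p\}$, the variety of $\Sigma$-groups contains $\Heis_\ell$ for some $\ell\ne p$ and is closed under extensions. Every isomorphism is then admissible, and Theorem D(ii) applies with $\DD=\CC$. If $\Sigma\subset\{p\}$, this variety lies in $\CC_p$, and the counterexamples above apply.
\end{proof}

\end{document}
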